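\documentclass[reqno,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sym}{\R^{d\times d}_{\rm sym}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}

\title[The failure of the Ornstein and Korn inequalities in $L^1$]{Sharp asymptotics for the failure of the Ornstein and Korn inequalities in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

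\begin{document}

\begin{abstract}
In this article, we determine the rate at which two classical elliptic estimates fail in $L^1$.
By a theorem of {\sc Ornstein}, the best constant in $\|\partial_1\partial_2f\|_{L^1}\le K_N(\|\partial_1^2f\|_{L^1}+\|\partial_2^2f\|_{L^1})$ for trigonometric polynomials of degree $N$ is unbounded.
The work of {\sc Kazaniecki and Wojciechowski} places its growth between $(\log N)^{1/2}$ and $\log N$.
We show that neither bound is sharp and that $K_N=(2+o(1))\log N/\log\log N$.
For Korn's inequality, the best constant is $(4+o(1))\log N/\log\log N$ in every dimension $d\ge2$.
The ansatz free upper bound adapts the stripe multipliers that {\sc Machill} introduced for the singularly perturbed Tartar square.
The lower bound is an iterated lamination whose normals perform a random walk.
As applications, we obtain the sharp $L^1$-Korn constant for finite elements and the optimal order in a singularly perturbed geometric rigidity estimate in $L^1$.
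\end{abstract}

\maketitle

\section{Introduction}
Given a displacement $u\colon\T^d\to\R^d$ on the torus $\T^d=\R^d/\Z^d$, $d\ge2$, its gradient splits into the strain and the infinitesimal rotation,
\begin{align*}
e(u)\coloneqq\tfrac12(\nabla u+\nabla u^T),\qquad W(u)\coloneqq\tfrac12(\nabla u-\nabla u^T).
\end{align*}
Korn's inequality $\|\nabla u\|_{L^p}\le C\|e(u)\|_{L^p}$, valid for $p\in(1,\infty)$, is the basic coercivity estimate of linearised elasticity. For $d=2$ and a scalar function $f$, the choice
\begin{align}\label{eq:embedding}
u=(\partial_1f,-\partial_2f),\qquad e(u)=\diag(\partial_1^2f,-\partial_2^2f),\qquad |W(u)|=\sqrt2\,|\partial_1\partial_2f|
\end{align}
turns it into a bound for the mixed derivative by the pure ones. Throughout, $|\cdot|$ is the Frobenius norm and $\|\cdot\|_1$ is the $L^1$-norm over the unit cell.

{\sc Ornstein} \cite{Or62} proved that the bound for the mixed derivative, and hence Korn's inequality, is false for $p=1$. Counterexamples necessarily oscillate on many length scales, and we ask how many are needed. Let $\mathcal T_N$ denote the real trigonometric polynomials with frequencies in $[-N,N]^d$. Let $K_N^{\rm Orn}$ and $K_N^{\rm Korn}(d)$ be the best constants in
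\begin{align}
\|\partial_1\partial_2f\|_1&\le K_N^{\rm Orn}\big(\|\partial_1^2f\|_1+\|\partial_2^2f\|_1\big), && f\in\mathcal T_N(\T^2),\label{eq:Orn}\\
\|\nabla u\|_1&\le K_N^{\rm Korn}(d)\,\|e(u)\|_1, && u\in\mathcal T_N(\T^d;\R^d).\label{eq:Korn}
\end{align}
Both constants are at most $C\log N$, since the estimates hold uniformly on each dyadic frequency band. {\sc Kazaniecki and Wojciechowski} \cite{KW24} studied this Bernstein-type problem and proved $K_N^{\rm Orn}\ge c(\log N)^{1/2}$. To our knowledge, the order of growth has remained open.

Our first result is an ansatz free estimate that improves on $\log N$. We formulate it as a singular perturbation, in which a surface energy limits the available length scales. Set
\begin{align*}
\Lambda(t)\coloneqq\frac{\log t}{\log\log t}\quad(t\ge16),\qquad \sigma(M)\coloneqq\lambda_{\max}(M)-\lambda_{\min}(M)\quad(M\in\Sym).
\end{align*}
The difference $\sigma$ of the extreme eigenvalues is a seminorm with $\sigma(M)\le\sqrt2|M|$. Mean values over $\T^d$ are denoted by $\langle\cdot\rangle$.

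\begin{theorem}[Upper bound]\label{th:upper}
Let $d\ge2$ and $\nu>0$. There is $\eps_0=\eps_0(d,\nu)>0$ such that for all $\eps\in(0,\eps_0)$ and all $u\in W^{1,1}_{\rm loc}(\R^d;\R^d)$ with periodic gradient $\nabla u\in BV(\T^d;\R^{d\times d})$ it holds that
\begin{align*}
\|W(u)-\langle W(u)\rangle\|_1\le\Lambda(\eps^{-1})\int_{\T^d}\Big(2\sqrt2\,\sigma(e(u))+\nu|e(u)|\Big)\di x+\eps\|De(u)\|_{TV(\T^d)}.
\end{align*}
\end{theorem}

For the fields \eqref{eq:embedding} we have $\sigma(e(u))=|\Delta f|$, so the leading term involves only the Laplacian. The term containing $\nu$ cannot be dropped. Indeed, a Green function smoothed at scale $1/N$ has $\|\Delta f\|_1\le C$ and $\|\partial_1\partial_2f\|_1\ge c\log N$. The second result shows that both the rate and the leading constant are optimal.

\begin{theorem}[Lower bound]\label{th:lower}
Let $\nu>0$. For all sufficiently large $N$ there exists $f\in\mathcal T_N(\T^2)$ such that
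\begin{align*}
\|\partial_1^2f\|_1\le1,\qquad\|\partial_2^2f-\partial_1^2f\|_1\le\nu,\qquad\|\partial_1\partial_2f\|_1\ge(4-\nu)\Lambda(N).
\end{align*}
\end{theorem}

Together, the two theorems settle the problem for \eqref{eq:Orn} and \eqref{eq:Korn}.

\begin{corollary}[Sharp asymptotics]\label{cor:main}
For every $d\ge2$ it holds that
\begin{align*}
\lim_{N\to\infty}\frac{\log\log N}{\log N}\,K_N^{\rm Orn}=2\qquad\text{and}\qquad\lim_{N\to\infty}\frac{\log\log N}{\log N}\,K_N^{\rm Korn}(d)=4.
\end{align*}
\end{corollary}

The same rate appears when the small scale is set by a mesh. It also governs the geometric rigidity estimate of {\sc Friesecke, James and M\"uller} \cite{FJM02}, which is known to fail in $L^1$ \cite{CFM05}.

\begin{corollary}[Finite elements and geometric rigidity]\label{cor:appl}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] Consider a shape-regular, quasi-uniform family of triangulations of $\T^d$ with mesh size $\eps\to0$. The best constant in $\|\nabla u\|_1\le K\|e(u)\|_1$ for continuous, piecewise affine $u\colon\T^d\to\R^d$ is $(4+o(1))\Lambda(\eps^{-1})$.
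\item[(ii)] There is $C=C(d)$ such that for all small $\eps>0$ and all $y\in W^{1,1}_{\rm loc}(\R^d;\R^d)$ with periodic gradient in $BV$ it holds that
\begin{align*}
\min_{Q\in SO(d)}\|\nabla y-Q\|_1\le C\Lambda(\eps^{-1})\|\dist(\nabla y,SO(d))\|_1+\eps\|D^2y\|_{TV(\T^d)}.
\end{align*}
The factor $\Lambda(\eps^{-1})$ cannot be replaced by $o(\Lambda(\eps^{-1}))$.
\end{enumerate}
\end{corollary}

Let us place these results in the literature. {\sc Conti, Faraco and Maggi} \cite{CFM05} derived counterexamples to $L^1$-estimates from laminates. {\sc Kirchheim and Kristensen} \cite{KK16} obtained Ornstein's theorem in general from a convexity property of one-homogeneous functions. We refer to \cite{FG22} for a short proof in the planar first-order case and to \cite{KSW17} for anisotropic operators. The quantitative bounds of \cite{KW24} rely on Riesz products. They also cover other families of derivatives, with rates $(\log N)^\phi$, $\phi<1$; those families are not treated here.

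The approach to Theorem~\ref{th:upper} comes from the study of microstructure. For the singularly perturbed Tartar square, {\sc R\"uland and Tribuzio} \cite{RT22} devised an iteration over frequency scales based on conical multipliers. {\sc Machill} \cite{Ma26} observed that the cones can be replaced by \emph{stripes}. Multipliers on stripes are one-dimensional convolutions and can be chosen bounded in the endpoint spaces. One step of the iteration then costs only a constant in the main term, however large the ratio $R$ of the two scales is. Powers of $R$ multiply only the elastic energy, which is small.

We transfer this idea to Korn's inequality. On a frequency band of ratio $R$, the singular integral that recovers $W(u)$ from $e(u)$ has $L^1$-norm of order $\log R$. If the strain is almost a scalar multiple of a fixed indefinite matrix, we replace the singular integral by a stripe multiplier and $\log R$ by a constant, see Proposition~\ref{prop:stripe}. Unlike in \cite{Ma26}, there are no wells and no small energy. The small quantity is instead the growth of the $L^1$-norm of the mollified strain from one scale to the next. Using this growth to detect scales on which a field has almost constant direction is an idea from \cite{ASW21,St22}. Strains of exactly constant direction were analysed in \cite{Ri11}, and Proposition~\ref{prop:stripe} can be read as a stable version of that analysis, uniform in the direction.

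Theorem~\ref{th:lower} starts from the mechanism of \cite{CFM05,KW24}, in which mass is concentrated alternately along the two diagonals. To reach the constant of Theorem~\ref{th:upper}, we tilt each lamination so that it transports the errors of all earlier ones. These errors then form a martingale and add up in the square mean.

\section{Upper bound}
The plan is to split the scales between $\eps$ and $1$ into $m$ blocks of ratio $R$. The direction of the strain is constant on a typical block up to an error $m^{-1/2}$, see Section~\ref{sec:direction}. By Section~\ref{sec:stripe}, such a block contributes at most $\sqrt2\int\sigma(e(u))$ to the rotation, up to a relative error of order $Rm^{-1/2}$. The parameters are chosen in Section~\ref{sec:proofupper}.

\subsection{The rotation in terms of the strain}
We abbreviate $e=e(u)$ and $W=W(u)$. For $a,b,c\in\R^d$ we write $M_{ab}\coloneqq a\cdot Mb$ and $\partial_c\coloneqq c\cdot\nabla$. The symmetry of second derivatives gives
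\begin{align}\label{eq:cesaro}
\partial_cW_{ab}=\partial_be_{ac}-\partial_ae_{bc}
\end{align}
and the Saint-Venant conditions
\begin{align}\label{eq:SV}
\partial_k\partial_le_{ij}+\partial_i\partial_je_{kl}=\partial_j\partial_le_{ik}+\partial_i\partial_ke_{jl}.
\end{align}
We also need a local parametrix. In $\R^n$, $n\ge2$, multiply the fundamental solution of the Laplacian by a function in $C_c^\infty(B_1)$ that equals one near the origin. The product $\Phi$ lies in $W^{1,1}$ and satisfies $\Delta\Phi=\delta_0-k$ with $k\in C_c^\infty(B_1)$. Hence, for smooth $v$ and $g$,
\begin{align}\label{eq:parametrix}
\Delta v=\Div g\qquad\Longrightarrow\qquad v=k*v+\sum_{i=1}^n\partial_i\Phi*g_i.
\end{align}

\subsection{Strains of almost constant direction}\label{sec:stripe}
For $P\in\Sym$ with $|P|=1$, let $\Pi_PM\coloneqq M-(P:M)P$. We write $D_hv\coloneqq v(\cdot+h)-v$.

\begin{proposition}[Stripe estimate]\label{prop:stripe}
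For every $\nu\in(0,1)$ there is $C_\nu=C_\nu(d)\ge1$ with the following property. For all $P\in\Sym$ with $|P|=1$, all $u\in C^\infty(\R^d;\R^d)$ and all $|h|\le C_\nu^{-1}$,
\begin{align*}
\int_{B_1}|D_hW|\di x\le\sqrt2\int_{B_{1+\nu}}\sigma(e)\di x+\nu\int_{B_3}|e|\di x+C_\nu\int_{B_3}\big(|\Pi_Pe|+|\nabla\Pi_Pe|\big)\di x.
\end{align*}
\end{proposition}

The point is that no derivative of the main part $P:e$ appears on the right-hand side.

\begin{proof}
After a rotation of coordinates, $P=\diag(p_1,\dots,p_d)$. Set
\begin{align*}
s\coloneqq P:e,\qquad E\coloneqq\Pi_Pe,\qquad\theta_{ij}\coloneqq\sqrt{(-p_ip_j)_+},\qquad t\coloneqq\frac{\nu}{10d^2}.
\end{align*}
Then $e=sP+E$ and $|s|\le|e|$. Errors are measured by
\begin{align*}
\mathcal R\coloneqq|h|\,\|e\|_{L^1(B_3)}+\|E\|_{L^1(B_3)}+\|\nabla E\|_{L^1(B_3)}.
\end{align*}
Constants $C$ depend only on $d$ and $\nu$, and $|h|\le1$ is small in terms of $d$ and $\nu$.

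Steps 1--3 treat a single entry of $W$, which we take to be $W_{12}$. By \eqref{eq:cesaro}, $\partial_kW_{12}=\partial_2E_{1k}-\partial_1E_{2k}$ for $k\ge3$. At the cost of an error $C\mathcal R$, we may therefore assume in these steps that $h$ lies in the $(x_1,x_2)$-plane.

\emph{Step 1 (The stripe multiplier)}: We show that if $p_1p_2\le0$, then
\begin{align}\label{eq:step1}
\|D_hW_{12}\|_{L^1(B_1)}\le6\theta_{12}\|e\|_{L^1(B_3)}+C\mathcal R.
\end{align}
There is an orthonormal basis $\tau,n$ of the $(x_1,x_2)$-plane with $P_{\tau\tau}=0$. Computing the determinant of the $2\times2$ block of $P$ in this basis gives $|P_{\tau n}|=\theta_{12}$. The function $w\coloneqq W_{\tau n}=\pm W_{12}$ satisfies, by \eqref{eq:cesaro},
\begin{align}\label{eq:transport}
\partial_\tau(w+e_{\tau n})=\partial_nE_{\tau\tau},\qquad\partial_n(w-e_{\tau n})=-\partial_\tau e_{nn}.
\end{align}
Fix a probability density $\chi\in C_c^\infty(-1,1)$ and let
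\begin{align*}
Sv(x)\coloneqq\int_\R v(x-r\tau)\chi(r)\di r.
\end{align*}
The symbol $\hat\chi(\xi\cdot\tau)$ of $S$ is concentrated on a stripe around $\R n$. As an operator from $L^1(B_3)$ to $L^1(B_2)$, $S$ has norm at most one, and $\partial_\tau S$ has norm at most $C$.

With $Z\coloneqq w+e_{\tau n}$ and $Y\coloneqq S(w-e_{\tau n})$ we decompose
\begin{align*}
w=(Z-SZ)+Y+(2Se_{\tau n}-e_{\tau n}).
\end{align*}
By \eqref{eq:transport}, the first term has $L^1(B_2)$-norm at most $C\mathcal R$. Moreover,
\begin{align*}
\partial_nY=-\partial_\tau Se_{nn},\qquad\partial_\tau Y=S\partial_nE_{\tau\tau}-2\partial_\tau Se_{\tau n},
\end{align*}
so $\|D_hY\|_{L^1(B_1)}\le C\mathcal R$. The last term contributes at most $6\|e_{\tau n}\|_{L^1(B_3)}$ to $\|D_hw\|_{L^1(B_1)}$. Since $|e_{\tau n}|\le\theta_{12}|e|+|E|$, this proves \eqref{eq:step1}.

\emph{Step 2 (Two transversal stripes)}: If $\theta\coloneqq\theta_{12}\ge t$, we improve the constant to
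\begin{align}\label{eq:step2}
\|D_hW_{12}\|_{L^1(B_1)}\le\int_{B_{1+\nu}}\sigma(e)\di x+C\mathcal R.
\end{align}
We may assume $p_1>0>p_2$. Note that $|p_1|,|p_2|\ge t^2$. The vectors
\begin{align*}
a\coloneqq(\sqrt{-p_2},\sqrt{p_1},0,\dots,0),\qquad b\coloneqq(\sqrt{-p_2},-\sqrt{p_1},0,\dots,0)
\end{align*}
satisfy $P_{aa}=P_{bb}=0$, $P_{ab}=2\theta^2$ and $W_{ab}=-2\theta W_{12}$. By \eqref{eq:cesaro},
\begin{align*}
\partial_a(W_{ab}+e_{ab})=\partial_bE_{aa},\qquad\partial_b(W_{ab}-e_{ab})=-\partial_aE_{bb}.
\end{align*}
Hence $Z_\pm\coloneqq W_{12}\pm\theta s$ obey $|\partial_aZ_-|+|\partial_bZ_+|\le C|\nabla E|$.

Write $h=h_a+h_b$ with $h_a\in\R a$ and $h_b\in\R b$. Then $|h_a|+|h_b|\le C|h|\le\nu$. Let $\approx$ denote equality up to a function of $L^1(B_1)$-norm at most $C\mathcal R$. Moving $Z_-$ along $a$ and $Z_+$ along $b$, we find
\begin{align*}
2W_{12}(x+h)&\approx Z_-(x+h_b)+Z_+(x+h_a),\\
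2W_{12}(x)&\approx Z_-(x+h_a)+Z_+(x+h_b).
\end{align*}
Subtracting gives $D_hW_{12}(x)\approx\theta\big(s(x+h_a)-s(x+h_b)\big)$. Now \eqref{eq:step2} follows from
\begin{align*}
2\theta|s|\le(p_1-p_2)|s|\le\sigma(sP)\le\sigma(e)+\sqrt2|E|.
\end{align*}

\emph{Step 3 (Definite blocks)}: We show that if $p_1p_2>0$, then
\begin{align}\label{eq:step3}
\|D_hW_{12}\|_{L^1(B_1)}\le C\mathcal R.
\end{align}
We may assume $p_2=\kappa^2p_1$ with $\kappa\in(0,1]$. By \eqref{eq:cesaro}, $w\coloneqq W_{12}$ satisfies
\begin{align}\label{eq:CR}
\partial_1w=p_1\partial_2s+g_1,\qquad\partial_2w=-\kappa^2p_1\partial_1s+g_2,\qquad|g_1|+|g_2|\le C|\nabla E|.
\end{align}
Thus $(\kappa\partial_1)^2w+\partial_2^2w=\kappa\partial_1(\kappa g_1)+\partial_2g_2$. On each plane parallel to the $(x_1,x_2)$-plane, we apply \eqref{eq:parametrix} in the variables $(x_1/\kappa,x_2)$. This yields
\begin{align*}
\|w-S'w\|_{L^1(B_2)}\le C\mathcal R,\qquad\text{where}\quad S'v(x)\coloneqq\int_{\R^2}v\big(x-(\kappa y_1,y_2,0,\dots,0)\big)k(y)\di y.
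\end{align*}
The operators $S'$, $\kappa\partial_1S'$ and $\partial_2S'$ are bounded from $L^1(B_3)$ to $L^1(B_2)$, uniformly in $\kappa$. Applying $S'$ to \eqref{eq:CR}, we obtain $\|D_hS'w\|_{L^1(B_1)}\le C\mathcal R$, and hence \eqref{eq:step3}.

\emph{Step 4 (Three large eigenvalues)}: Suppose that three eigenvalues, say $p_1,p_2,p_3$, have modulus at least $t^2$. We show that
\begin{align}\label{eq:step4}
\|D_hW\|_{L^1(B_1)}\le C\mathcal R.
\end{align}
Write $v\equiv0$ if $v$ is a linear combination of second derivatives of entries of $E$, with constant coefficients bounded by $C$. For distinct indices $i,k,l$, \eqref{eq:SV} gives
\begin{align*}
p_i\partial_k^2s+p_k\partial_i^2s\equiv0,\qquad p_i\partial_k\partial_ls\equiv0.
\end{align*}
By the first relation, the pairwise sums of the three functions $p_i^{-1}\partial_i^2s$, $i\le3$, are $\equiv0$. Hence so is each of them. Taking $i=1$ then gives $\partial_k^2s\equiv0$ for every $k$. The second relation, with $i\in\{1,2,3\}\setminus\{k,l\}$, gives $\partial_k\partial_ls\equiv0$ for $k\ne l$.

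So all second derivatives of $e$ are $\equiv0$. By \eqref{eq:cesaro}, each entry of $W$ therefore solves $\Delta W_{ij}=\Div g$ for some $g$ with $|g|\le C|\nabla E|$. From \eqref{eq:parametrix} in $\R^d$ we get $\|W-k*W\|_{L^1(B_2)}\le C\mathcal R$. From \eqref{eq:cesaro} we get $\|\nabla(k*W)\|_{L^1(B_2)}\le C\|e\|_{L^1(B_3)}$. This proves \eqref{eq:step4}.

\emph{Step 5 (Conclusion)}: If $\theta_{ij}\ge t$ for two different pairs $i<j$, then Step 4 applies. Otherwise we use $|D_hW|\le\sqrt2\sum_{i<j}|D_hW_{ij}|$. We apply \eqref{eq:step2} to the pair with $\theta_{ij}\ge t$, if there is one, and \eqref{eq:step1} or \eqref{eq:step3} to all other pairs. In both cases
\begin{align*}
\|D_hW\|_{L^1(B_1)}\le\sqrt2\int_{B_{1+\nu}}\sigma(e)\di x+3\sqrt2\,d^2t\,\|e\|_{L^1(B_3)}+C\mathcal R.
\end{align*}
Since $3\sqrt2\,d^2t\le\nu/2$, the assertion follows once $C|h|\le\nu/2$.
\end{proof}

\subsection{The direction of the strain across scales}\label{sec:direction}
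If averaging hardly decreases the $L^1$-norm of a field, then the field has almost constant direction on the averaging scale. We use the following form of this fact, compare \cite{ASW21,St22}.

\begin{lemma}[Control via the loss of mass]\label{lem:direction}
Let $\Gamma\in C_c(\R^d)$ be a probability density and $e\in L^1(\T^d;\Sym)$. Set $P\coloneqq(\Gamma*e)/|\Gamma*e|$, with a fixed unit matrix as value where $\Gamma*e=0$. Then
\begin{align*}
\int_{\T^d}\int_{\R^d}\Gamma(z-y)\,|\Pi_{P(z)}e(y)|\di y\di z\le\Big(2\|e\|_1\big(\|e\|_1-\|\Gamma*e\|_1\big)\Big)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
For $|P|=1$ we have $|\Pi_PM|^2=|M|^2-(P:M)^2\le2|M|(|M|-P:M)$. With respect to $\Gamma(z-y)\di y\di z$, the integral of $|e(y)|$ is $\|e\|_1$ and that of $P(z):e(y)$ is $\|\Gamma*e\|_1$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th:upper}}\label{sec:proofupper}
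\begin{proof}[Proof of Theorem~\ref{th:upper}]
Let $\nu\in(0,1)$ and let $C_\nu$ be as in Proposition~\ref{prop:stripe}. Constants $C$ depend only on $d$, and constants $C'$ on $d$ and $\nu$.

\emph{Step 1 (The scales)}: Let $m\in\N$ and $R\ge16C_\nu$, and put $\ell_j\coloneqq R^{-j}$. Fix a probability density $\phi\in C_c^\infty(B_1)$ that is positive on $\overline B_{3/4}$, and let $\phi_j\coloneqq\ell_j^{-d}\phi(\cdot/\ell_j)$. Define
\begin{align*}
u^{m+1}\coloneqq u,\qquad u^j\coloneqq\phi_j*u^{j+1}\quad\text{for }j=m,m-1,\dots,-1,
\end{align*}
and write $e^j,W^j$ for the strain and rotation of $u^j$. By Jensen's inequality, $\|e^j\|_1$ and $\int_{\T^d}\sigma(e^j)$ are nondecreasing in $j$. In particular,
\begin{align}\label{eq:defects}
\delta_j\coloneqq\|e^{j+1}\|_1-\|e^{j-2}\|_1\ge0,\qquad\sum_{j=1}^m\delta_j\le3\|e\|_1.
\end{align}
At the two ends of the range of scales, \eqref{eq:cesaro} and the Poincar\'e inequality give
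\begin{align}\label{eq:ends}
\|W-W^m\|_1\le CR^{-m}\|De\|_{TV},\qquad\|W^0-\langle W\rangle\|_1\le C\|\nabla e^0\|_1\le C\|e\|_1.
\end{align}

\emph{Step 2 (One block)}: Fix $j\in\{1,\dots,m\}$ and $|h|\le\ell_{j-1}$, and set $r\coloneqq C_\nu\ell_{j-1}$. For a constant unit matrix $P$ we have $\Pi_Pe^j=\phi_j*\Pi_Pe^{j+1}$, and therefore
\begin{align*}
\int_{B_{3r}(x)}\big(|\Pi_Pe^j|+r|\nabla\Pi_Pe^j|\big)\di y\le C'R\int_{B_{4r}(x)}|\Pi_Pe^{j+1}|\di y.
\end{align*}
Proposition~\ref{prop:stripe}, rescaled to $B_r(x)$, thus yields
\begin{align}\label{eq:local}
\fint_{B_r(x)}|D_hW^j|\le\sqrt2(1+\nu)^d\fint_{B_{(1+\nu)r}(x)}\sigma(e^j)+3^d\nu\fint_{B_{3r}(x)}|e^j|+C'R\fint_{B_{4r}(x)}|\Pi_Pe^{j+1}|.
\end{align}

Let $\Gamma\coloneqq\phi_{j-2}*\phi_{j-1}*\phi_j$, so that $\Gamma*e^{j+1}=e^{j-2}$. Let $P(z)$ be the field associated with $\Gamma$ and $e^{j+1}$ in Lemma~\ref{lem:direction}. We use \eqref{eq:local} with $P=P(z)$, average over $z\in B_{\ell_{j-2}/4}(x)$ and integrate over $x\in\T^d$. As $R\ge16C_\nu$, all $y\in B_{4r}(x)$ satisfy $|z-y|\le\ell_{j-2}/2$, and there $\Gamma(z-y)\ge C^{-1}\ell_{j-2}^{-d}$. Consequently,
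\begin{align*}
\int_{\T^d}\fint_{B_{\ell_{j-2}/4}(x)}\fint_{B_{4r}(x)}|\Pi_{P(z)}e^{j+1}(y)|\di y\di z\di x
&\le C\int_{\T^d}\int_{\R^d}\Gamma(z-y)|\Pi_{P(z)}e^{j+1}(y)|\di y\di z\\
&\le C(\|e\|_1\delta_j)^{1/2}.
\end{align*}
The difference $W^{j-1}-W^j$ is an average of $D_hW^j$ over $|h|\le\ell_{j-1}$. Hence
\begin{align}\label{eq:block}
\|W^j-W^{j-1}\|_1\le\sqrt2\int_{\T^d}\sigma(e)\di x+C\nu\|e\|_1+C'R(\|e\|_1\delta_j)^{1/2}.
\end{align}

\emph{Step 3 (Optimization)}: We sum \eqref{eq:block} over $j$ and use \eqref{eq:defects}, \eqref{eq:ends} and the Cauchy--Schwarz inequality. This gives
\begin{align}\label{eq:summed}
\|W-\langle W\rangle\|_1\le\sqrt2\,m\int_{\T^d}\sigma(e)\di x+\big(C\nu m+C'R\sqrt m+C\big)\|e\|_1+CR^{-m}\|De\|_{TV}.
\end{align}
With the constants of \eqref{eq:summed}, choose $R\coloneqq\nu\sqrt m/C'$, and let $m$ be the least integer for which $R\ge16C_\nu$ and $CR^{-m}\le\eps$. Since $\log(R^m)=(\frac12+o(1))m\log m$, we have $m=(2+o(1))\Lambda(\eps^{-1})$ as $\eps\to0$. For small $\eps$, \eqref{eq:summed} is then the asserted estimate with $C\nu$ in place of $\nu$. As $\nu$ is arbitrary, the theorem follows.
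\end{proof}

\section{Lower bound}
We construct a function whose pure second derivatives are almost equal and concentrate in $m$ successive laminations. The normals alternate between directions close to $(1,1)$ and $(1,-1)$, so that the contributions to the mixed derivative alternate in sign. In view of \eqref{eq:summed}, the ratio of consecutive length scales has to be of order $\sqrt m$. The construction is given in Section~\ref{sec:construction} and converted into a trigonometric polynomial in Section~\ref{sec:prooflower}.

\subsection{Explicit construction}\label{sec:construction}
\subsubsection{Preparations}
Fix $\gamma\in(0,\frac1{20})$ and let $\Omega\coloneqq(0,1)^2$. Choose a smooth $1$-periodic function $g$ and a cut-off $\zeta\in C_c^\infty(\Omega;[0,1])$ such that
\begin{align*}
\int_0^1g\di t=0,\qquad\eta\coloneqq\min(1+g)>0,\qquad\int_0^1\sqrt{1+g}\di t\le\gamma,\qquad|\Omega\cap\{\zeta\ne1\}|\le\gamma.
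\end{align*}
For instance, $1+g$ may be a small constant plus a narrow bump. Let $G$ be periodic with $G''=g$. Throughout Section~\ref{sec:construction}, constants $C$ depend only on $\gamma$ and on these choices.

Given $m\in\N$, we set
\begin{align}\label{eq:parameters}
\alpha\coloneqq\min\{\gamma,\eta/8\},\qquad\lambda\coloneqq\lceil A\sqrt m\,\rceil,\qquad R\coloneqq B\lambda,\qquad\ell_j\coloneqq R^{-j}.
\end{align}
Here $A,B\in\N$ will be chosen large, independently of $m$. For $|c|\le2$, the building block is
\begin{align*}
\psi_c(y)\coloneqq\lambda^{-2}\zeta(y)\,G\big(\lambda(y_1+cy_2)\big).
\end{align*}
By the product rule,
\begin{align}\label{eq:hessian}
D^2\psi_c=(X_c-1)\begin{pmatrix}1&c\\c&c^2\end{pmatrix}+T_c,\qquad|T_c|\le\frac C\lambda,\qquad|\nabla T_c|\le C,
\end{align}
where $X_c(y)\coloneqq1+\zeta(y)g(\lambda(y_1+cy_2))$. Since $X_c=(1-\zeta)+\zeta(1+g)$ and $\lambda$ is an integer,
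\begin{align}\label{eq:X}
X_c\ge\eta,\qquad|\nabla X_c|\le C\lambda,\qquad\int_\Omega\sqrt{X_c}\di y\le2\gamma.
\end{align}

\subsubsection{The iteration}
Let $\mathcal Q_j$ be the partition of $\Omega$ into squares $Q=x_Q+\ell_j\Omega$. These partitions are nested. Starting from $\varphi_0\coloneqq0$, we define $\varphi_1,\dots,\varphi_m\in C_c^\infty(\Omega)$. Given $\varphi_j$ and $Q\in\mathcal Q_j$, put
\begin{align*}
a_j\coloneqq1+\partial_1^2\varphi_j,\quad b_j\coloneqq1+\partial_2^2\varphi_j,\qquad a_Q\coloneqq\fint_Qa_j\di x,\quad q_Q\coloneqq\frac1{a_Q}\fint_Qb_j\di x.
\end{align*}
The positivity of $a_Q$ is part of Lemma~\ref{lem:induction} below. We call $Q$ \emph{active} if $|q_{\tilde Q}-1|\le\gamma$ for every $\tilde Q\in\mathcal Q_0\cup\dots\cup\mathcal Q_j$ containing $Q$. On an active square we set $c_Q\coloneqq(-1)^j\sqrt{q_Q}$ and
\begin{align}\label{eq:iteration}
\varphi_{j+1}(x)\coloneqq\varphi_j(x)+a_Q\ell_j^2\,\psi_{c_Q}\Big(\frac{x-x_Q}{\ell_j}\Big),\qquad X_Q(x)\coloneqq X_{c_Q}\Big(\frac{x-x_Q}{\ell_j}\Big).
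\end{align}
On all other squares we set $\varphi_{j+1}\coloneqq\varphi_j$ and $X_Q\coloneqq1$. The slope $c_Q$ is chosen so that, to leading order, both $a_j$ and $b_j$ are multiplied by $X_Q$.

\begin{lemma}[One step of the iteration]\label{lem:induction}
If $A$ and $B$ are sufficiently large, then for all $j\le m$ and $Q\in\mathcal Q_j$ we have $a_Q>0$ and
\begin{align}\label{eq:hyp}
|\nabla a_j|\le\frac{\alpha a_Q}{\ell_j},\qquad|\nabla(b_j-q_Qa_j)|\le\frac{a_Q}{\lambda\ell_j}\qquad\text{on }Q.
\end{align}
Moreover, if $j<m$ and $Q'\in\mathcal Q_{j+1}$ is contained in $Q$, then
\begin{align}\label{eq:child}
|q_{Q'}-q_Q|\le\frac C\lambda,\qquad a_{Q'}\le2a_QX_Q\quad\text{on }Q'.
\end{align}
\end{lemma}

\begin{proof}
For $j=0$ we have $a_0=b_0=1$. Assume that $a_Q>0$ and that \eqref{eq:hyp} holds on $Q\in\mathcal Q_j$. Both $a_j-a_Q$ and $b_j-q_Qa_j$ have mean zero on $Q$, so
\begin{align}\label{eq:osc}
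|a_j-a_Q|\le2\alpha a_Q,\qquad|b_j-q_Qa_j|\le\frac{2a_Q}\lambda\qquad\text{on }Q.
\end{align}
For large $A$, \eqref{eq:hessian} and \eqref{eq:X} then give, on $Q$,
\begin{align}\label{eq:newa}
|a_{j+1}-a_QX_Q|\le\Big(2\alpha+\frac C\lambda\Big)a_Q\le\frac\eta2a_Q,\qquad|\nabla a_{j+1}|\le\frac{C\lambda a_Q}{\ell_j}.
\end{align}
In particular $a_{Q'}\ge\eta a_Q/2>0$.

Let $v\coloneqq b_{j+1}-q_Qa_{j+1}$. As $c_Q^2=q_Q$ on active squares, the leading term of \eqref{eq:hessian} does not contribute to $v$. Whether or not $Q$ is active, we thus have
\begin{align*}
|v|\le\frac{Ca_Q}\lambda,\qquad|\nabla v|\le\frac{Ca_Q}{\ell_j}\qquad\text{on }Q.
\end{align*}
Since $q_{Q'}-q_Q=a_{Q'}^{-1}\fint_{Q'}v$, the first bound in \eqref{eq:child} follows. Using $\ell_j=B\lambda\ell_{j+1}$, we obtain on $Q'$
\begin{align*}
|\nabla a_{j+1}|\le\frac CB\,\frac{a_{Q'}}{\ell_{j+1}},\qquad
|\nabla(b_{j+1}-q_{Q'}a_{j+1})|\le|\nabla v|+\frac C\lambda|\nabla a_{j+1}|\le\frac CB\,\frac{a_{Q'}}{\lambda\ell_{j+1}}.
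\end{align*}
For $B\ge C/\alpha$ this is \eqref{eq:hyp} on $Q'$. Finally, \eqref{eq:osc} for $Q'$, together with \eqref{eq:newa} and $X_Q\ge\eta$, gives $a_{Q'}\le\frac43a_{j+1}\le2a_QX_Q$ on $Q'$.
\end{proof}

\begin{lemma}[$m$th-order construction]\label{lem:construction}
There are $A,B\in\N$ such that for all sufficiently large $m$ we have $a_m>0$ and
\begin{align*}
\|a_m\|_1=1,\qquad\|b_m-a_m\|_1\le\gamma,\qquad\|\partial_1\partial_2\varphi_m\|_1\ge2m(1-18\gamma),\qquad\|D^3\varphi_m\|_1\le CR^m.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:osc} every $a_j$ is positive, and $\int_\Omega a_j=1$ because $\varphi_j$ has compact support. In particular $\sum_{Q\in\mathcal Q_j}a_Q|Q|=1$. As $|D^3\psi_c|\le C\lambda$, this gives $\|D^3\varphi_m\|_1\le C\lambda\sum_{j<m}R^j\le CR^m$.

\emph{Step 1 (The pure derivatives)}: For $Q\in\mathcal Q_j$, the restriction of $\varphi_m-\varphi_j$ to $Q$ is compactly supported in $Q$. Hence $\int_Qa_m=\int_Qa_j$ and $\int_Qb_m=\int_Qb_j$.

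Consider the probability measure $\mu\coloneqq a_m\di x$, and let $q_j$ be the function equal to $q_Q$ on each $Q\in\mathcal Q_j$. Then $q_j$ is the conditional expectation of $b_m/a_m$ with respect to $\mu$ and $\mathcal Q_j$. So $(q_j)$ is a $\mu$-martingale with $q_0=1$. Its increments are orthogonal, and \eqref{eq:child} yields
\begin{align}\label{eq:variance}
\int_\Omega(q_m-1)^2\di\mu\le\frac{Cm}{\lambda^2}\le\frac C{A^2}.
\end{align}
For large $A$, Doob's maximal inequality and \eqref{eq:osc} now give
\begin{align}\label{eq:doob}
\mu\Big(\max_{j\le m}|q_j-1|>\gamma\Big)\le\gamma,\qquad\|b_m-a_m\|_1\le\frac2\lambda+\int_\Omega|q_m-1|\di\mu\le\gamma.
\end{align}

\emph{Step 2 (Almost disjoint masses)}: Let $\rho_j$ equal $a_Q$ on active squares $Q\in\mathcal Q_j$ and zero elsewhere. By \eqref{eq:doob} and \eqref{eq:osc},
\begin{align}\label{eq:rho}
1-\gamma\le\|\rho_j\|_1\le1,\qquad\|a_j-\rho_j\|_1\le3\gamma.
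\end{align}
Subsquares of inactive squares are inactive. Hence \eqref{eq:child} and \eqref{eq:X} imply
\begin{align*}
\fint_Q\sqrt{\rho_{j+1}}\di x\le3\gamma\sqrt{\rho_j|_Q}\qquad\text{for all }Q\in\mathcal Q_j.
\end{align*}
Iterating, we get $\int_\Omega\sqrt{\rho_i\rho_j}\le(3\gamma)^{j-i}$ for $i<j$.

For nonnegative numbers $r_j$ and arbitrary signs, isolating the largest term shows that $|\sum_j\pm r_j|\ge\sum_jr_j-2\sum_{i<j}\sqrt{r_ir_j}$. Therefore
\begin{align}\label{eq:disjoint}
\Big\|\sum_{j=1}^{m-1}(-1)^{j-1}\rho_j\Big\|_1\ge(m-1)(1-\gamma)-12\gamma m.
\end{align}
(For products of independent random variables, lower bounds of this type are due to Lata{\l}a \cite{La14}.)

\emph{Step 3 (The mixed derivative)}: On active squares $Q\in\mathcal Q_j$ we have $|c_Q-(-1)^j|\le\gamma$. By \eqref{eq:hessian},
\begin{align*}
\big|\partial_1\partial_2(\varphi_{j+1}-\varphi_j)-(-1)^j(a_{j+1}-a_j)\big|\le\gamma|a_{j+1}-a_j|+\frac{Ca_Q}\lambda\qquad\text{on }Q.
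\end{align*}
On inactive squares the left-hand side vanishes. So, up to an $L^1$-error of at most $2\gamma m+Cm/\lambda$, the function $\partial_1\partial_2\varphi_m$ equals
\begin{align*}
\sum_{j=0}^{m-1}(-1)^j(a_{j+1}-a_j)=-a_0+2\sum_{j=1}^{m-1}(-1)^{j-1}a_j+(-1)^{m-1}a_m.
\end{align*}
With \eqref{eq:rho} and \eqref{eq:disjoint} we conclude that $\|\partial_1\partial_2\varphi_m\|_1\ge2m(1-17\gamma)-4-C\sqrt m$. For large $m$ this is the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lower}}\label{sec:prooflower}
\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $\gamma>0$ be small and extend $\varphi_m$ from Lemma~\ref{lem:construction} periodically. Below, $C_0$ denotes absolute constants, while $C$ may depend on $\gamma$.

\emph{Step 1 (Removing the mean)}: The functions $a_m$ and $b_m$ have mean one, so they are not derivatives of periodic functions. Subtracting the mean would lose a factor two, and we modulate instead. With $M\coloneqq\lceil\gamma^{-1}\rceil$ and $\beta(x)\coloneqq\cos(2\pi(x_1+x_2))$, set
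\begin{align*}
F(x)\coloneqq\beta(x)\big(M^{-2}\varphi_m(Mx)-(2\pi)^{-2}\big).
\end{align*}
Since $\varphi_m\in C_c^\infty(\Omega)$, we have $\|\varphi_m\|_1\le\|\partial_i\varphi_m\|_1\le\|\partial_i^2\varphi_m\|_1\le3$ for $i=1,2$. Thus, up to errors of $L^1$-norm at most $C_0\gamma$, the derivatives $\partial_1^2F$, $\partial_2^2F$ and $\partial_1\partial_2F$ equal
\begin{align*}
\beta\,a_m(M\cdot),\qquad\beta\,b_m(M\cdot),\qquad\beta\big(1+(\partial_1\partial_2\varphi_m)(M\cdot)\big),
\end{align*}
respectively.

The Lipschitz function $|\beta|$ has mean $2/\pi$. Freezing it on squares of side $1/M$ shows that $\big|\|\beta\,v(M\cdot)\|_1-\frac2\pi\|v\|_1\big|\le C_0\gamma\|v\|_1$ for every $v\in L^1(\T^2)$. For large $m$ we therefore obtain
\begin{align}\label{eq:F}
\|\partial_1^2F\|_1\le\tfrac2\pi(1+C_0\gamma),\qquad\|\partial_2^2F-\partial_1^2F\|_1\le C_0\gamma,\qquad\|\partial_1\partial_2F\|_1\ge\tfrac2\pi\,2m(1-C_0\gamma).
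\end{align}
Moreover $\|D^3F\|_1\le CR^m$.

\emph{Step 2 (Truncation of the frequencies)}: Let $F_N\in\mathcal T_N(\T^2)$ be the convolution of $F$ with the tensor product of two Fej\'er kernels of degree $N$. This kernel is a probability density, so the first two bounds in \eqref{eq:F} persist for $F_N$. Its first absolute moment is at most $C_0N^{-1}\log N$, whence
\begin{align}\label{eq:truncation}
\|\partial_1\partial_2(F-F_N)\|_1\le C\,\frac{\log N}N\,R^m.
\end{align}

\emph{Step 3 (Optimization)}: Recall from \eqref{eq:parameters} that $R=B\lceil A\sqrt m\,\rceil$. Let $m$ be the largest integer with $R^m\le N/\log N$. Then the right-hand side of \eqref{eq:truncation} is at most $C$. Since $\log(R^m)=(\frac12+o(1))m\log m$, we have $m=(2+o(1))\Lambda(N)$.

Divide $F_N$ by $\frac2\pi(1+C_0\gamma)$. The resulting polynomial has the required properties if $\gamma$ is small in terms of $\nu$ and $N$ is large.
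\end{proof}

\begin{remark}[Comparison with fixed normals]
With the fixed slopes $c_Q=(-1)^j$, the iteration \eqref{eq:iteration} is a localised Riesz product. Each step then adds an error of order $1/\lambda$ to $\|b_m-a_m\|_1$. The triangle inequality requires $\lambda\ge Cm$, which yields only half of the constant in Theorem~\ref{th:lower}. The adapted slopes replace the triangle inequality by the orthogonality in \eqref{eq:variance}. This is the counterpart of the square root in Lemma~\ref{lem:direction}, and it is the reason why the two bounds match.
\end{remark}

\section{Consequences}
We use Bernstein's inequality $\|\partial_iv\|_1\le2\pi N\|v\|_1$ for $v\in\mathcal T_N$. Together with \eqref{eq:cesaro}, it gives
\begin{align}\label{eq:bernstein}
\|D^2u\|_1\le C\|\nabla e(u)\|_1\le CN\|e(u)\|_1\qquad\text{for }u\in\mathcal T_N(\T^d;\R^d).
\end{align}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
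For $u\in\mathcal T_N(\T^d;\R^d)$ we have $\langle W(u)\rangle=0$. Theorem~\ref{th:upper} with $\eps=1/N$ and \eqref{eq:bernstein} yield, for large $N$,
\begin{align*}
\|W(u)\|_1\le2\sqrt2\,\Lambda(N)\int_{\T^d}\sigma(e(u))\di x+(\nu\Lambda(N)+C)\|e(u)\|_1.
\end{align*}
As $\sigma\le\sqrt2|\cdot|$, we get $K_N^{\rm Korn}(d)\le(4+o(1))\Lambda(N)$. For the fields \eqref{eq:embedding} we have $\sigma(e(u))\le|\partial_1^2f|+|\partial_2^2f|$, and hence $K_N^{\rm Orn}\le(2+o(1))\Lambda(N)$.

Conversely, let $f$ be as in Theorem~\ref{th:lower}. It shows that $K_N^{\rm Orn}\ge\frac{4-\nu}{2+\nu}\Lambda(N)$. The field $u_N\coloneqq(\partial_1f,-\partial_2f,0,\dots,0)$ on $\T^d$ satisfies
\begin{align}\label{eq:uN}
\|e(u_N)\|_1\le\sqrt2+\nu,\qquad\|\nabla u_N\|_1\ge\sqrt2(4-\nu)\Lambda(N).
\end{align}
Since $\nu$ is arbitrary, both limits follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:appl}]
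(i) The strain of a finite element function is piecewise constant, so $\|De(u)\|_{TV}\le C\eps^{-1}\|e(u)\|_1$. The upper bound follows from Theorem~\ref{th:upper}.

For the lower bound, take $u_N$ from \eqref{eq:uN} with $N=\lfloor\nu/\eps\rfloor$. The Scott--Zhang interpolant \cite{SZ90} satisfies $\|\nabla(u-I_\eps u)\|_1\le C\eps\|D^2u\|_1$. For $u=u_N$ this is at most $C\nu$, by \eqref{eq:bernstein}. Thus $I_\eps u_N$ satisfies \eqref{eq:uN} up to errors $C\nu$.

(ii) Let $\mathcal E\coloneqq\|\dist(\nabla y,SO(d))\|_1$. By Lipschitz truncation \cite[Proposition~A.1]{FJM02}, there is a map $v$ on $(0,1)^d$ with
\begin{align*}
\|\nabla v\|_{L^\infty}\le C,\qquad\|\nabla y-\nabla v\|_1\le C\int_{\{|\nabla y|>2\sqrt d\}}|\nabla y|\di x\le C\mathcal E.
\end{align*}
By the rigidity estimate \cite[Theorem~3.1]{FJM02}, there is $Q\in SO(d)$ with
\begin{align*}
\int_{(0,1)^d}|\nabla v-Q|^2\di x\le C\int_{(0,1)^d}\dist^2(\nabla v,SO(d))\di x\le C\mathcal E.
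\end{align*}
Every matrix $H$ satisfies $|\frac12(H+H^T)-I|\le\dist(H,SO(d))+2|H-I|^2$, as one sees by comparing $H$ with a nearest rotation. Taking $H=Q^T\nabla v$, we find that $u(x)\coloneqq Q^Ty(x)-x$ obeys $\|e(u)\|_1\le C\mathcal E$.

Theorem~\ref{th:upper}, applied with $\eps/2$, now gives
\begin{align*}
\|\nabla y-\langle\nabla y\rangle\|_1\le C\Lambda(\eps^{-1})\mathcal E+\tfrac\eps2\|D^2y\|_{TV}.
\end{align*}
The estimate follows, because $\dist(\langle\nabla y\rangle,SO(d))\le\mathcal E+\|\nabla y-\langle\nabla y\rangle\|_1$.

For optimality, suppose that the estimate holds with a number $K$ in place of $C\Lambda(\eps^{-1})$. Insert $y(x)=x+tu_N(x)$ with $N=\lfloor1/\eps\rfloor$ and $\nu=1$. As $\langle\nabla y\rangle=I$, the left-hand side is at least $\frac t2\|\nabla u_N\|_1$. Dividing by $t$ and letting $t\downarrow0$, we obtain from \eqref{eq:bernstein} that $\frac12\|\nabla u_N\|_1\le(K+C)\|e(u_N)\|_1$. By \eqref{eq:uN}, $K\ge c\Lambda(\eps^{-1})$ for small $\eps$.
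\end{proof}

\end{document}
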